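\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{range}

\begin{document}
\title{Minimal Banach spaces cannot be classified up to subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the classification of Banach spaces up to subspaces, which is the object of Gowers' program, has the largest possible complexity already for minimal spaces. To every analytic equivalence relation there corresponds a Borel family of minimal reflexive spaces with unconditional bases, in which equivalent parameters give isomorphic spaces and inequivalent parameters give totally incomparable ones. A variant holds for uniformly convex quasi-minimal spaces.
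\end{abstract}
\maketitle

\section*{Introduction}

The program of W.T.~Gowers \cite{G} asks for a classification of Banach spaces up to subspaces. One looks for a list of disjoint hereditary classes such that every space has a subspace in one of them. The dichotomies of Gowers and of V.~Ferenczi and C.~Rosendal \cite{FR} give six main classes, refined in \cite{FR} to nineteen. The last two of the six to receive an example were class (2), by Ferenczi and Th.~Schlumprecht \cite{FS}, and class (4), by S.A.~Argyros, A.~Manoussakis and A.~Pelczar-Barwacz \cite{AMP}.

It is natural to ask where these refinements can end. A space is \emph{minimal} if it embeds into each of its subspaces. Two spaces \emph{have a common subspace} if some infinite dimensional space embeds into both, and are \emph{totally incomparable} otherwise. A space is \emph{quasi-minimal} if any two of its subspaces have a common subspace. Among quasi-minimal spaces, having a common subspace is an equivalence relation, and equivalent spaces cannot belong to disjoint hereditary classes. Among minimal spaces this relation is biembeddability, and each of its classes is hereditary. Thus the finest possible list has one entry for each biembeddability class of minimal spaces, and to complete the program one would have to describe these classes.

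For the standard examples the invariants are simple. The spaces $\ell_p$ are told apart by a number, and Tsirelson type spaces defined by finitely many families by an ordinal and a number \cite{LM}. By contrast, Ferenczi, A.~Louveau and Rosendal \cite{FLR} proved that isomorphism of separable Banach spaces is a \emph{complete analytic} equivalence relation: every analytic equivalence relation is Borel reducible to it. That theorem is quoted in \cite{FR} as a reason to settle for a classification up to subspaces. It says nothing about the latter, since its spaces all contain $\ell_2$ and are distinguished by the set of $p$ for which they contain $\ell_p$.

We prove that passing to subspaces does not lower the complexity at all, even in the last and best behaved of the six classes.

\begin{thmA}
Let $\E$ be an analytic equivalence relation on a standard Borel space. There is a Borel family $(X_\xi)$ of minimal reflexive Banach spaces with $1$-unconditional bases such that
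\begin{enumerate}
\item if $\xi\,\E\,\eta$, then $X_\xi$ and $X_\eta$ are isomorphic;
\item otherwise $X_\xi$ and $X_\eta$ are totally incomparable.
\end{enumerate}
\end{thmA}

These spaces contain $\ell_\infty^n$'s uniformly. The complexity persists for quasi-minimal spaces with good local structure.

\begin{thmB}
For every such $\E$ there is a Borel family $(V_\xi)$ of uniformly convex quasi-minimal spaces with $1$-unconditional bases such that $V_\xi$ and $V_\eta$ have a common subspace if and only if $\xi\,\E\,\eta$.
\end{thmB}

Taking for $\E$ isomorphism itself, we see that classifying minimal spaces up to subspaces is as hard as classifying all separable spaces up to isomorphism. Take instead the relation $E_1$ of eventual equality of real sequences, which is not Borel reducible to the orbit relation of any Borel action of a Polish group \cite{KeL}. It follows that minimal spaces, up to subspaces, admit no Borel assignment of complete invariants which are real numbers, countable structures up to isomorphism, or orbits of such an action.

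The parameters of our spaces are the normal trees of Louveau and Rosendal \cite{LR}, as in \cite{FLR}. The underlying norm is of the type of Schlumprecht's space \cite{S}, built from weighted $\ell_p$-operations with $p\to1$. O.~Kurka \cite{Ku} has earlier coded descriptive data in the admissibility condition of a Tsirelson norm. The new ingredient here is a \emph{cost}, charged separately to each branch of the tree-analysis of a functional. It counts how many nodes of a normal tree $T$ are needed to account for the weights and positions met along the branch. Cutting a branch changes its cost by at most one, and this keeps the space minimal. On the other hand, the cost detects on every subsequence of the basis which analytic set is coded by $T$.

Several known ideas enter the proofs. The recovery of the basis in every subspace has its origin in \cite{AS}; see also \cite{MP}. The use of intertwined supports to produce $\ell_\infty^n$ is due to D.~Kutzarova and P.K.~Lin \cite{KL}. The separate treatment of even and odd blocks comes from the proof that the dual of Tsirelson's space is minimal \cite{CJT}. The Schr\"oder--Bernstein argument for unconditional bases goes back to B.~Mityagin and is used in \cite{FLR}. Uniformly convex versions of Schlumprecht's space were obtained by interpolation in \cite{CKKM}.

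The spaces are defined in Section 1, and Section 2 contains the basic estimations. Minimality and the isomorphisms are established in Section 3, and total incomparability in Section 4. Theorem B is derived in Section 5.

\section{The norming trees}

All spaces are real, subspaces are closed and infinite dimensional, and $\N=\{1,2,\dots\}$, $\omega=\N\cup\{0\}$. A family of spaces is \emph{Borel} if it is given, up to isometry, by a Borel map into the standard Borel space of subspaces of $C[0,1]$. This holds when the spaces are completions of one vector space of countable dimension and the norm of each vector is a Borel function of the parameter \cite[Lemma 2.4]{Ku}.

Put $m_0=n_0=q_0=1$, write $M_j=m_0m_1\cdots m_j$, and for $j\geq1$ let
\[
m_j=2^jM_{j-1},\qquad n_j=(2^jM_j)^{q_{j-1}},\qquad q_j=2^jn_j .
\]
These sequences increase, and
\begin{equation}\label{par}
\prod_{j\geq1}n_j^{1/q_j}\leq2,\qquad \sum_{j\geq0}\frac1{q_j}\leq2,\qquad \sum_{j\geq1}\frac1{n_j}\leq\frac12 .
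\end{equation}

\subsection{Normal trees and the cost}
A \emph{normal tree} is a non-empty set $T$ of pairs $(u,s)\in\{0,1\}^d\times\omega^d$, $d\geq0$, which is closed under taking initial segments and under increasing the entries of $s$. It codes the analytic set
\[
A(T)=\{\alpha\in\{0,1\}^\N:\ \exists\gamma\in\omega^\N\ \forall d\ \ (\alpha|d,\gamma|d)\in T\}.
\]
For $\beta\in\omega^\N$ write $S\leq_\beta T$ if $(u,s+\beta|d)\in T$ for every $(u,s)\in S$ of length $d$. By normality $\beta$ can be increased, and we always take it non-decreasing. Write $S\equiv T$ if $S\leq_\beta T$ and $T\leq_\beta S$ for some $\beta$. The only descriptive set theory we need is the following.

\begin{theorem}[{\cite{LR}, \cite[Section 5]{FLR}}]\label{LR}
For every analytic equivalence relation $\E$ there is a Borel map $\xi\mapsto T_\xi$ into the normal trees such that $T_\xi\equiv T_\eta$ if $\xi\,\E\,\eta$, and $A(T_\xi)\neq A(T_\eta)$ otherwise.
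\end{theorem}

Enumerate the non-empty finite binary strings as $(\sigma_j)_{j\geq1}$, in order of length, and let $\sqsubseteq$ mean ``is an initial segment of''. For $\alpha\in\{0,1\}^\N$ put $L_\alpha=\{j:\sigma_j\sqsubseteq\alpha\}$.

\begin{definition}
A \emph{history} is a sequence $h=((j_i,s_i))_{i=1}^d$ of pairs of positive integers with $j_1<\dots<j_d$ and $s_1\leq\dots\leq s_d$. The $j_i$ are its \emph{labels} and the $s_i$ its \emph{positions}. It is \emph{$T$-admissible} if $d\leq1$, or if there is $u\in\{0,1\}^d$ with
\[
(u,(s_1,\dots,s_d))\in T\quad\text{and}\quad u|i\sqsubseteq\sigma_{j_i}\ \text{ for all } i\leq d .
\]
The \emph{cost} $c_T(h)$ is the least number of consecutive $T$-admissible segments into which $h$ can be cut. The empty history has cost $0$.
\end{definition}

\begin{lemma}\label{cost}
\begin{enumerate}
\item[(i)] The cost does not increase if we pass to a subsequence or raise the positions.
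\item[(ii)] If a history $h$ is the concatenation of $h'$ and $h''$, then
\[c_T(h')+c_T(h'')-1\leq c_T(h)\leq c_T(h')+c_T(h'').\]
\item[(iii)] Let $S\leq_\beta T$. If $h=((j_i,s_i))$ and $h'=((j_i,s_i'))$ are histories with $s'_i\geq s_i+\beta_{j_i}$, then $c_T(h')\leq c_S(h)$.
\item[(iv)] Let $\alpha\notin A(T)$. For every infinite history with labels in $L_\alpha$, the $T$-costs of its initial segments tend to infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Raising the positions preserves admissibility, by normality. If $u$ witnesses admissibility and $i_1<\dots<i_e$, then $u|e$ is a witness for the corresponding subsequence, since $s_r\leq s_{i_r}$ and $u|r\sqsubseteq u|i_r$. This gives (i) and (ii). For (iii), the $r$-th term of a segment has label at least $r$, so its position is raised by at least $\beta_r$.

For (iv), suppose that some tail $((j_i,s_i))_{i\geq1}$ has all its initial segments admissible. The witness for length $d\geq2$ is an initial segment of $\sigma_{j_d}$, so it equals $\alpha|d$. Then $(s_i)$ shows that $\alpha\in A(T)$, which is false. Hence the history contains infinitely many successive non-admissible segments. Each of them has to be cut.
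\end{proof}

\subsection{Graded spaces}
A \emph{graded space} is a space $\R^d$, $d\geq1$, with norms $|\cdot|_0\leq|\cdot|_1\leq\dots$ for which the unit vector basis is $1$-unconditional and $|\cdot|_j\leq2m_j|\cdot|_0$. We fix a sequence $(E_k)_{k\in\N}$ of graded spaces, each with an eventually constant sequence of norms, having two properties.
\begin{enumerate}
\item[(U1)] The set $U$ of those $k$ for which $E_k=\R$, with every norm equal to the absolute value, is infinite.
\item[(U2)] For every graded space $F$ and every $J$ there are infinitely many $k$ such that $\dim E_k=\dim F$ and $\frac12|\cdot|_j^F\leq|\cdot|_j^{E_k}\leq2|\cdot|^F_j$ for all $j\leq J$.
\end{enumerate}
Such a sequence exists by separability, because the norms $|\cdot|_{\min(j,J)}$ of a graded space again form a graded space. For $k\in U$ let $e_k$ be the unit vector of $E_k$.

We work with finitely supported sequences $x=(x(k))_k$, $x(k)\in E_k$. Supports, ranges and block sequences refer to the index $k$, and $x<y$ means $\max\supp x<\min\supp y$. Put $\norm{x}_*=\sum_k\sup_j|x(k)|_j$. Fix an increasing function $\kappa:\N\to\N$ such that
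\begin{equation}\label{kappa}
\norm{x}_*\leq2^{-t}m_{\kappa(t)}\max_k|x(k)|_0\qquad\text{whenever }\supp x\subset[1,t].
\end{equation}

\subsection{The space $X_T$}
In a rooted tree, $u\preceq v$ means that $u$ lies on the path from the root to $v$. The parent of $v$ is denoted by $v^-$. Nodes which are not leaves are called \emph{inner}.

\begin{definition}
Let $j\geq0$. A \emph{$j$-tree} is a finite rooted tree $\tau$, with more than one node, carrying the following structure.
\begin{enumerate}
\item The leaves are distinct positive integers, forming a set $\supp\tau$. For each node $v$, the set $\supp v$ of leaves $k\succeq v$ is an interval of $\supp\tau$.
\item Each inner node $v$ has an integer \emph{label} $\ell(v)$. The root has label $j$, and labels strictly increase along branches.
\item Each node $v$ other than the root has a \emph{coefficient} $a(v)\geq0$. For each inner node $v$ we have $\sum_{u^-=v}a(u)^{q_{\ell(v)}}\leq1$.
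\end{enumerate}
\end{definition}

Given a node $v$, let $\bar a(v)$ be the product of the coefficients of the non-root nodes $u\preceq v$. Let $u_1\prec\dots\prec u_d$ be the inner non-root nodes $u\preceq v$, and put
\[
h(v)=\big((\ell(u_i),\min\supp u_i)\big)_{i=1}^d,\qquad m(v)=\prod_{i=1}^d m_{\ell(u_i)} .
\]
For a normal tree $T$ define
\[
\theta_T(v)=\frac{\bar a(v)}{m(v)}\,2^{-c_T(h(v))},\qquad
\tau_T(x)=\sum_{k\in\supp\tau}\theta_T(k)\,|x(k)|_{\ell(k^-)} ,
\]
and let $\norm{x}_{T,j}$ be the supremum of $\tau_T(x)$ over all $j$-trees $\tau$. The space $X_T$ is the completion of the finitely supported sequences under $\norm{\cdot}_T=\norm{\cdot}_{T,0}$. We omit $T$ when it is fixed. For a finite interval $B$, we denote by $X_T[B]$ the space of vectors supported in $B$.

\begin{remarks}\label{rem}
(i) We have $\max_k|x(k)|_j\leq\norm{x}_j\leq\norm{x}_*$. The bases of the spaces $E_k$ together form a basis which is $1$-unconditional for every $\norm{\cdot}_j$.

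(ii) If $x\in E_k$, then $\norm{x}_j=|x|_j$. Indeed, if $k^-$ is not the root, then $\theta(k)\leq1/(2m_{\ell(k^-)})$, so $\tau(x)\leq|x|_0$. In particular $\norm{e_k}_j=1$ for $k\in U$.

(iii) To \emph{prune} a tree is to delete some leaves, together with the inner nodes left without leaves. This can only raise positions, so $\theta(k)$ does not decrease for the remaining leaves. Hence in estimating $\tau(x)$ from above we may assume $\supp\tau\subset\supp x$.

(iv) For fixed $\tau$ and $x$, the number $\tau_T(x)$ depends on the membership in $T$ of finitely many pairs. Thus $T\mapsto\norm{x}_T$ is lower semicontinuous, and the family $(X_T)$ is Borel.
\end{remarks}

\section{Basic estimations}

\subsection{Operations on trees}

\begin{lemma}\label{graded}
We have $\norm{x}_j\leq\norm{x}_{j+1}$ and $\norm{x}_j\leq2m_j\norm{x}$. Hence $X_T[B]$, with the norms $\norm{\cdot}_j$, is a graded space.
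\end{lemma}

\begin{proof}
In a $j$-tree, give the root the label $j+1$. Remove each child $v$ of the root labelled $j+1$, and attach the children of $v$ to the root, with their coefficients multiplied by $a(v)$. The result is a $(j+1)$-tree, and neither $\theta(k)$ nor $\ell(k^-)$ has decreased for any leaf. For the second inequality, with $j\geq1$, make the root of a $j$-tree the only child, with coefficient $1$, of a new root labelled $0$. Each $m(k)$ is multiplied by $m_j$, and each cost grows by at most one.
\end{proof}

\begin{lemma}\label{graft}
Let $y_1,\dots,y_n$ be supported in intervals $B_1<\dots<B_n$, and let $k_r=\min B_r$. If $\tau$ is a $j$-tree with leaves among the $k_r$, then
\[
\Big\|\sum_ry_r\Big\|_j\geq\sum_{k_r\in\supp\tau}\theta(k_r)\norm{y_r}_{\ell(k_r^-)} .
\]
In particular
\begin{equation}\label{lower}
2m_j\Big\|\sum_{r=1}^ny_r\Big\|\geq\Big\|\sum_{r=1}^ny_r\Big\|_j\geq n^{-1/q_j}\sum_{r=1}^n\norm{y_r}.
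\end{equation}
\end{lemma}

\begin{proof}
For each leaf $k_r$ take an $\ell(k_r^-)$-tree $\tau^r$ with leaves in $B_r$. Replace $k_r$ by the children of the root of $\tau^r$, with their subtrees, and multiply the coefficients of these children by $a(k_r)$. We obtain a $j$-tree. The history of a leaf coming from $\tau^r$ is $h(k_r)$, with raised positions, followed by its history in $\tau^r$. By Lemma \ref{cost}(i),(ii), the value of the new tree on $\sum y_r$ is at least $\sum\theta(k_r)\tau^r(y_r)$. For \eqref{lower}, let all $k_r$ be children of the root, with coefficients $n^{-1/q_j}$.
\end{proof}

\begin{lemma}\label{anti}
Let $j\geq1$, and let $G$ be a set of pairwise incomparable non-root nodes of a tree, whose parents have labels less than $j$. If $0\leq\mu_g\leq1/n_j$ and $\sum_{g\in G}\mu_g\leq1$, then
\[
\sum_{g\in G}\bar a(g)\mu_g\leq\frac{2^{-j}}{M_j}.
\]
\end{lemma}

\begin{proof}
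Put $q=q_{j-1}$. Every proper ancestor $v$ of a node of $G$ satisfies $\sum_{u^-=v}a(u)^q\leq1$. Hence $\sum_G\bar a(g)^q\leq1$. By H\"older's inequality,
\[
\sum_G\bar a(g)\mu_g\leq\Big(\sum_G\bar a(g)^q\mu_g\Big)^{1/q}\leq n_j^{-1/q}=\frac{2^{-j}}{M_j}.\qedhere
\]
\end{proof}

\subsection{Averages}

\begin{lemma}\label{aver}
Let $J\geq1$ and $n^{1/q_J}\geq4m_J$. If $x_1<\dots<x_n$ and $\norm{x_i}\leq1$, then $\norm{\sum_ix_i}_J\leq2n$. Every block subspace of $X_T$ contains a finitely supported $y$ with $\norm{y}=1$ and $\norm{y}_J\leq4$.
\end{lemma}

\begin{proof}
Let $\tau$ be a $J$-tree, $q=q_J$ and $B_i=\ran x_i$. Suppose that some child $v$ of the root has leaves on both sides of $B_i$. Then all leaves in $B_i$ belong to $\supp v$. Attaching $v$ alone to a root labelled $0$ shows that $\tau(x_i)\leq\norm{x_i}\leq1$.

For any other $i$, each child of the root whose support meets $B_i$ has its first or last leaf in $B_i$. Let $b_i$ be the $\ell_q$-norm of the coefficients of these children. Then $\sum b_i^q\leq2$, and pruning gives $\tau(x_i)\leq b_i\norm{x_i}_J\leq2m_Jb_i$. Therefore
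\[
\tau\Big(\sum_ix_i\Big)=\sum_i\tau(x_i)\leq n+4m_Jn^{1-1/q}\leq2n .
\]

It remains to find such $x_1<\dots<x_n$ in a given block subspace with $\norm{\sum x_i}\geq n/2$. This is James' blocking argument. If there were none, every sum of $n^r$ successive normalized vectors of the subspace would have norm at most $(n/2)^r$. This contradicts \eqref{lower} when $n^{1/q_j}<2$ and $r$ is large.
\end{proof}

\subsection{Comparison of block sequences}
For finite intervals $B_1<B_2<\dots$ we always write
\[
J_1=0,\qquad J_{n+1}=\kappa(\max B_n).
\]
The intervals are \emph{$\beta$-separated} if $\min B_{n+1}>\max B_n+\beta_{J_{n+1}}$ for all $n$. The next proposition is the main tool of the paper. When $S=T$ it applies with $\beta=0$, and so to any successive intervals.

\begin{proposition}\label{key}
Let $S\leq_\beta T$ and let $(B_n)$ be $\beta$-separated. Suppose that $x_n,y_n$ are supported in $B_n$, that finitely many of them are non-zero, and that
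\[
\norm{x_n}_{S,j}\leq\norm{y_n}_{T,j}\qquad\text{for all }n\text{ and all }j\leq J_n .
\]
Then $\norm{\sum x_n}_S\leq19\norm{\sum y_n}_T$.
\end{proposition}

\begin{proof}
Put $x=\sum x_n$, $y=\sum y_n$, and let $\tau$ be a $0$-tree with leaves in $\bigcup B_n$. By \eqref{kappa}, the leaves $k\in B_n$ with $\ell(k^-)>J_{n+1}$ contribute to $\tau_S(x)$, over all $n$, at most
\[
\sum_n\frac{\norm{x_n}_*}{m_{J_{n+1}}}\leq\sum_n2^{-n}\norm{x_n}_S\leq\norm{y}_T .
\]
Prune these leaves, and assume that some leaf remains. Now
\begin{equation}\label{small}
\text{every inner node with a leaf in $B_n$ has label at most $J_{n+1}$,}
\end{equation}
and it suffices to prove $\tau_S(x)\leq18\norm{y}_T$. Below, $n$ ranges over the indices for which $C_n=B_n\cap\supp\tau$ is non-empty.

Say that a node $v$ \emph{covers} $n$ if $v$ is the root, or if $C_n\subset\supp v$ and $\min\supp v<\min B_n$. The nodes covering $n$ are inner, and they form an initial part of a branch. Let $v_n$ be the last of them. It is the root or has a leaf in an earlier interval, so $\ell(v_n)\leq J_n$ by \eqref{small}.

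Every child of $v_n$ whose support meets $B_n$ has its first or last leaf in $B_n$. This is clear if there are at least two such children. If there is only one, its support contains $C_n$ and it does not cover $n$, so its first leaf is in $B_n$. Let $b_n$ be the $\ell_q$-norm of the coefficients of these children, where $q=q_{\ell(v_n)}$. It follows that
\begin{equation}\label{twice}
\sum_{n:\,v_n=v}b_n^{\,q_{\ell(v)}}\leq2\qquad\text{for each inner node }v .
\end{equation}
Take the subtree rooted at $v_n$, prune it to $C_n$, and divide the coefficients of the children of its root by $b_n$ (if $b_n=0$, then $\tau_S(x_n)=0$). This is an $\ell(v_n)$-tree. By Lemma \ref{cost}(i),(ii),
\begin{equation}\label{cut}
\tau_S(x_n)\leq2\theta_S(v_n)b_n\norm{x_n}_{S,\ell(v_n)}\leq2\theta_S(v_n)b_n\norm{y_n}_{T,\ell(v_n)} .
\end{equation}

We build a new tree $\tau'$. Its inner nodes are the $v_n$ and their ancestors, with the old labels and coefficients. To $v_n$ we attach the leaf $k_n=\min B_n$, with coefficient $b_n$. Finally, we multiply the coefficients of the children of every inner node $v$ by $3^{-1/q_{\ell(v)}}$. By \eqref{twice}, the condition on coefficients holds.

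Let $v$ be an inner non-root node of $\tau'$. Let $s$ and $t$ be its first and last leaves in $\tau$, with $s\in B_r$. Its leaves in $\tau'$ are the $k_n$ such that $v$ covers $n$, that is, such that $n>r$ and $\max C_n\leq t$. They form an interval of $\supp\tau'$, so $\tau'$ is a $0$-tree. Moreover, by \eqref{small}, each of them is at least
\[
\min B_{r+1}>\max B_r+\beta_{J_{r+1}}\geq s+\beta_{\ell(v)} .
\]
By Lemma \ref{cost}(iii), the $T$-cost of the history of $k_n$ in $\tau'$ is at most $c_S(h(v_n))$. By \eqref{par}, the extra factors along a branch have product at least $1/9$. So the weight $\theta_T(k_n)$ in $\tau'$ is at least $\theta_S(v_n)b_n/9$. Lemma \ref{graft} and \eqref{cut} give
\[
\norm{y}_T\geq\frac19\sum_n\theta_S(v_n)b_n\norm{y_n}_{T,\ell(v_n)}\geq\frac1{18}\tau_S(x).\qedhere
\]
\end{proof}

\section{The minimality}

The proof has three steps. We find a subsequence of $(e_k)_{k\in U}$ in every subspace. We embed every graded space into the span of such a subsequence. Then we glue these embeddings together.

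\begin{lemma}\label{subseq}
Every subspace of $X_T$ contains an isomorphic copy of $[e_d:d\in D]$ for some infinite $D\subset U$.
\end{lemma}

\begin{proof}
By the usual perturbation argument it suffices to consider a block subspace $Y$. Using Lemma \ref{aver}, choose inductively successive intervals $B_n$, integers $d_n\in B_n\cap U$, and normalized $y_n\in Y$ supported in $B_n$ with $\norm{y_n}_{J_n}\leq4$. Then $\norm{e_{d_n}}_j\leq\norm{y_n}_j\leq4\norm{e_{d_n}}_j$ for $j\leq J_n$. By Proposition \ref{key}, the sequences $(y_n)$ and $(e_{d_n})$ are equivalent.
\end{proof}

\begin{proposition}\label{univ}
Let $F$ be a graded space, let $J\geq0$, and let $D\subset U$ be infinite. There is a linear map $R:F\to\operatorname{span}\{e_d:d\in D\}$ such that
\[
\tfrac1{16}|x|_i\leq\norm{Rx}_{T,i}\leq5|x|_i\qquad(x\in F,\ 0\leq i\leq J).
\]
\end{proposition}

\begin{proof}
For $0\leq j\leq J$ choose a finite set $\Phi_j\subset F^*$ with $\frac12|x|_j\leq\max_{\varphi\in\Phi_j}|\varphi(x)|\leq|x|_j$. Let $\Gamma$ be the set of triples $\lambda=(j,\varphi,r)$ with $j\leq J$, $\varphi\in\Phi_j$ and $1\leq r\leq n_j$. Choose $L\geq J$ with $2^L\geq4m_J\#\Gamma$, and distinct integers $l_\lambda>L$, $\lambda\in\Gamma$.

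For $\lambda=(j,\varphi,r)$ take an arithmetic progression in the real interval $(\frac{r-1}{n_j},\frac r{n_j})$, with $n_{l_\lambda}$ terms and step $\delta_\lambda=1/(n_jn_{l_\lambda})$. After small translations these progressions are pairwise disjoint. Map their union into $D$ by a strictly increasing map. Let $D_\lambda$ be the image of the $\lambda$-th progression, and let $\hat k\in(0,1)$ be the point sent to $k$. Define
\[
z_\lambda=\frac{m_{l_\lambda}}{n_{l_\lambda}}\sum_{k\in D_\lambda}e_k,\qquad
Rx=\sum_{\lambda=(j,\varphi,r)\in\Gamma}\frac{\varphi(x)}{n_j}\,z_\lambda .
\]

By \eqref{lower} and \eqref{par}, $\norm{z_\lambda}\geq1/4$. For $\varphi\in\Phi_i$ the vectors $z_{(i,\varphi,r)}$, $r\leq n_i$, are successive. So unconditionality and \eqref{lower} give $\norm{Rx}_i\geq|\varphi(x)|/8$, which proves the lower estimate.

For the upper estimate let $|x|_i=1$, and let $\tau$ be an $i$-tree with leaves in $\bigcup D_\lambda$. For $\lambda=(j,\varphi,r)$ put $b_\lambda=|\varphi(x)|$. Then $b_\lambda\leq2m_j$, and $b_\lambda\leq1$ if $j\leq i$. Writing $l=l_\lambda$, a leaf $k\in D_\lambda$ contributes to $\tau(Rx)$ at most
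\[
b_\lambda\delta_\lambda m_l\,\bar a(k)/m(k).
\]
We first dispose of two kinds of leaves $k\in D_\lambda$.
\begin{enumerate}
\item[(a)] Suppose that $\ell(k^-)<l$, or that $\ell(k^-)=l$ and $k$ is the smallest child of $k^-$ in $D_\lambda$. Associate with $k$ the node $k$ in the first case and $k^-$ in the second. These nodes are distinct and incomparable, and their parents have labels less than $l$. By Lemma \ref{anti} with $\mu_g=\delta_\lambda$, such leaves contribute at most $b_\lambda2^{-L}$.
\item[(b)] Suppose that $\ell(k^-)>l$, or that $\ell(k^-)=l$ and the parent of $k^-$ has label greater than $L$. Then $m(k)\geq2^Lm_l$, so such leaves also contribute at most $b_\lambda2^{-L}$.
\end{enumerate}
Over all $\lambda$, these contributions add up to at most $4m_J2^{-L}\#\Gamma\leq1$.

Let $G$ be the set of parents of the remaining leaves. A node $v\in G$ has label $l_\lambda>L$ for a unique $\lambda=(j,\varphi,r)$, while $\ell(v^-)\leq L$. So the nodes of $G$ are incomparable. Let $\mu_v$ be $\delta_\lambda$ times the number of remaining leaves with parent $v$. Clearly $\mu_v\leq1/n_j$. The smallest child of $v$ in $D_\lambda$ was counted in (a), so $\mu_v$ is at most the length of the convex hull of $\{\hat k:k\in\supp v\}$. These hulls are disjoint, whence $\sum_G\mu_v\leq1$.

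The remaining leaves with parent $v$ contribute at most $b_\lambda\mu_v\bar a(v)/m(v^-)$. If $j\leq i$, this is at most $\mu_v$. If $j>i$ and $\ell(v^-)\geq j$, then $v^-$ is not the root, so $m(v^-)\geq m_j$ and the contribution is at most $2\mu_v$. Finally, for each fixed $j>i$, Lemma \ref{anti} bounds the total contribution of the corresponding nodes with $\ell(v^-)<j$ by $2m_j2^{-j}/M_j\leq2^{1-j}$. Altogether $\tau(Rx)\leq1+2+2=5$.
\end{proof}

\begin{lemma}\label{glue}
Let $S\equiv T$, and let $\mathcal R$ be a family of linear maps with the following property. For every finite interval $I$ and every $J$ there are a finite interval $I'>I$ and a map $R:X_S[I]\to X_T[I']$ in $\mathcal R$ such that
\[
\tfrac1{16}\norm{x}_{S,j}\leq\norm{Rx}_{T,j}\leq5\norm{x}_{S,j}\qquad(x\in X_S[I],\ j\leq J).
\]
Then there are a partition of $\N$ into intervals $I_1<I_2<\dots$ and maps $R_n:X_S[I_n]\to X_T[I_n']$ in $\mathcal R$, with $I_1'<I_2'<\dots$, which together define an isomorphic embedding of $X_S$ into $X_T$.
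\end{lemma}

\begin{proof}
Let $\beta$ witness $S\equiv T$, and put $I_1=\{1\}$. Given $I_n$, choose $R_n$ and $I_n'$ for $J=\kappa(\min I_n)$, and put $B_n=[\min I_n,\max I_n']$. Let $I_{n+1}$ begin immediately after $I_n$ and end beyond $\max B_n+\beta_{\kappa(\max B_n)}$.

Both sequences $(B_{2n})$ and $(B_{2n-1})$ are $\beta$-separated, and $\kappa(\max B_{n-2})\leq\kappa(\min I_n)$. Apply Proposition \ref{key} in both directions to each of them. It shows that the $R_n$ with even $n$ define an isomorphic embedding, and so do those with odd $n$. These two embeddings have disjointly supported domains and disjointly supported ranges. By unconditionality their sum is an isomorphic embedding.
\end{proof}

\begin{theorem}\label{minimal}
Every space $X_T$ is minimal and reflexive. If $S\equiv T$, then the bases of $X_S$ and $X_T$ are permutatively equivalent.
\end{theorem}

\begin{proof}
Let $D\subset U$ be infinite. By Lemma \ref{graded} and Proposition \ref{univ}, applied to tails of $D$, the maps with values in $\operatorname{span}\{e_d:d\in D\}$ satisfy the assumption of Lemma \ref{glue} for $S=T$. Hence $X_T$ embeds into $[e_d:d\in D]$. By Lemma \ref{subseq}, $X_T$ is minimal.

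By \eqref{lower}, $X_T$ does not contain $c_0$. By (U2) and Remark \ref{rem}(ii) it contains $\ell_\infty^n$'s uniformly, so it does not embed into $\ell_1$. Being minimal, it does not contain $\ell_1$. As its basis is unconditional, it is reflexive by James' theorem.

Now let $S\equiv T$, and denote the common basis by $(f_i)_{i\in\N}$. By Lemma \ref{graded}, (U2) and Remark \ref{rem}(ii), Lemma \ref{glue} applies to the formal identities from the spaces $X_S[I]$ onto the spaces $E_k$. This gives an injection $\pi:\N\to\N$ such that $(f_i)$ in $X_S$ is equivalent to $(f_{\pi(i)})$ in $X_T$. By symmetry there is such an injection $\pi'$ in the other direction. The proof of the Schr\"oder--Bernstein theorem yields a permutation of $\N$ which agrees with $\pi$ on some set and with the inverse of $\pi'$ on its complement. By unconditionality, this permutation induces an isomorphism of $X_S$ onto $X_T$.
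\end{proof}

\section{Total incomparability}

We now recover $A(T)$ from an arbitrary subspace of $X_T$. The test vectors are iterated averages of non-uniform depth.

\begin{definition}
Let $\alpha\in\{0,1\}^\N$. An \emph{$\alpha$-pattern} is a finite rooted tree $\Pi$, with more than one node, such that
\begin{enumerate}
\item its leaves form an initial segment of $\N$, and the leaves below each node form an interval;
\item its inner nodes, including the root, carry pairwise distinct labels from $L_\alpha$, increasing along branches;
\item a node labelled $j$ has exactly $n_j$ children.
\end{enumerate}
For a leaf $r$, let $P(r)$ be the set of labels on its branch, and put
\[
\mu_r=\prod_{j\in P(r)}n_j^{-1},\qquad\rho_r=\prod_{j\in P(r)}m_j .
\]
\end{definition}

Thus $\mu$ is a probability measure on the leaves. The leaves below one child of the node labelled $j$ have measure at most $1/n_j$.

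\begin{lemma}\label{in}
Let $\alpha\in A(S)$. There is a sequence of integers $(\gamma_r)$ with the following property. Every $\alpha$-pattern has a set $G$ of leaves, with $\mu(G)\geq1/2$, such that
\[
\Big\|\sum_ry_r\Big\|_S\geq\frac14\sum_{r\in G}\frac{\norm{y_r}_S}{\rho_r}
\]
whenever the $y_r$ are supported in successive intervals $B_r$ with $\min B_r\geq\gamma_r$.
\end{lemma}

\begin{proof}
Take a non-decreasing $\gamma$ with $(\alpha|d,\gamma|d)\in S$ for all $d$. Let $G$ consist of the leaves whose branch never passes to the first child of a node. By \eqref{par}, $\mu(G)\geq1/2$.

Prune the pattern to $G$ and rename the leaf $r$ as $k_r=\min B_r$. Give the children of the node labelled $j$ the coefficients $n_j^{-1/q_j}$. Attach the old root, with coefficient $1$, to a new root labelled $0$. We obtain a $0$-tree with $\bar a(k_r)\geq1/2$ and $m(k_r)=\rho_r$.

Let $v$ be the $i$-th inner node on a branch of the pattern. Every $r\in G$ below $v$ satisfies $r>i$, since the first child of each of the $i$ nodes $u\preceq v$ supplies a different leaf preceding $r$. So the $i$-th position in any history $h(k_r)$ is at least $\gamma_i$. Its $i$-th label $j$ is at least the $i$-th element of $L_\alpha$, so $\alpha|i\sqsubseteq\sigma_j$. Hence $h(k_r)$ is $S$-admissible and $\theta_S(k_r)\geq1/(4\rho_r)$. Lemma \ref{graft} completes the proof.
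\end{proof}

\begin{lemma}\label{out}
Let $\alpha\notin A(T)$, let $d_1<d_2<\dots$ belong to $U$, and let $K\in\N$. There is an $\alpha$-pattern such that
\[
\Big\|\sum_r\mu_r\rho_re_{d_r}\Big\|_T\leq4\cdot2^{-K}.
\]
\end{lemma}

\begin{proof}
We grow $\Pi$ depth first, from left to right. When a node $w$ is reached, let $r(w)$ be the first positive integer not yet used as a leaf. It will be the first leaf below $w$. If $w_1\prec\dots\prec w_{e+1}=w$ is the path from the root, put
\[
h^+(w)=\big((\ell(w_i),d_{r(w_{i+1})})\big)_{i=1}^e .
\]
If $c_T(h^+(w))\geq K$, declare $w$ to be the leaf $r(w)$. Otherwise give $w$ a label $j\in L_\alpha$, greater than $K$ and than all labels used so far, and give it $n_j$ children. If the process did not stop, K\"onig's lemma would give an infinite branch along which the cost stays below $K$, contrary to Lemma \ref{cost}(iv). So we obtain a pattern, and $c_T(h^+(r))\geq K$ for every leaf $r$.

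Rename the leaf $r$ as $d_r$, so that our vector is $x=\sum_k\mu_k\rho_ke_k$. Let $\tau$ be a $0$-tree with $\supp\tau\subset\supp x$. Then
\[
\tau_T(x)=\sum_{k\in\supp\tau}\mu_k\,\bar a(k)\,\frac{\rho_k}{m(k)}\,2^{-c_T(h(k))}.
\]
Let $Q(k)$ be the set of labels of $h(k)$. Let $j(k)$ be the largest element of the symmetric difference of $P(k)$ and $Q(k)$, or $0$ if the two sets are equal. We split the leaves into four groups and show that each contributes at most $2^{-K}$.

\emph{Group 1: $j(k)\in Q(k)$ and $j(k)>K$.} With $j=j(k)$ we have $\rho_k/m(k)\leq M_{j-1}/m_j\leq2^{-K}$, and the bound follows.

\emph{Group 2: $j(k)\in P(k)$.} Fix $j>K$ and consider the leaves of this group with $j(k)=j$. For them $\rho_k/m(k)\leq M_j$. Let $w$ be the node of $\Pi$ labelled $j$. Let $g(k)$ be the first node on the branch of $k$ in $\tau$ which is a leaf or has label greater than $j$. Since $j\notin Q(k)$, its parent has label less than $j$. Distinct nodes $g(k)$ are incomparable.

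The sets $P(k)$ and $Q(k)$ agree above $j$. So either $g(k)=k$ and $k$ is a child of $w$, or $g(k)$ has the same label as the child of $w$ above $k$. The labels of $\Pi$ are distinct, so in both cases $g(k)$ determines this child. The leaves with a given $g(k)$ therefore have measure at most $1/n_j$. As $\bar a(k)\leq\bar a(g(k))$, Lemma \ref{anti} bounds the contribution for this $j$ by $2^{-j}$. Now sum over $j>K$.

For each remaining leaf $j(k)\leq K$. Hence $P(k)\subset Q(k)$ and $\rho_k/m(k)\leq1$. For $j\in P(k)$, let $g_j(k)$ be the node labelled $j$ on the branch of $k$ in $\tau$. Let $w_j(k)$ be the node which follows the node labelled $j$ on the branch of $k$ in $\Pi$. Call $k$ \emph{late at $j$} if $\min\supp g_j(k)$ is greater than the first leaf below $w_j(k)$.

\emph{Group 3: the remaining leaves which are late at some $j$.} Fix $j>K$. If $k$ is late at $j$, then $\min\supp g_j(k)$ lies between $k$ and the first leaf below $w_j(k)$, so it is itself a leaf below $w_j(k)$. Thus $g_j(k)$ determines $w_j(k)$, and the leaves late at $j$ with a given $g_j(k)$ have measure at most $1/n_j$. Apply Lemma \ref{anti} to the nodes of $\tau$ labelled $j$. The leaves late at $j$ contribute at most $2^{-j}$, and we sum over $j>K$.

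\emph{Group 4: all other leaves.} The subsequence of $h(k)$ with labels in $P(k)$ turns into $h^+(k)$ when its positions are suitably raised. By Lemma \ref{cost}(i), $c_T(h(k))\geq c_T(h^+(k))\geq K$, and the bound follows.
\end{proof}

\begin{theorem}\label{incomp}
If $A(S)\neq A(T)$, then $X_S$ and $X_T$ are totally incomparable.
\end{theorem}

\begin{proof}
By symmetry, let $\alpha\in A(S)\setminus A(T)$, and take $(\gamma_r)$ from Lemma \ref{in}. If the spaces have a common subspace, then $X_T$ embeds into $X_S$ by minimality. The sequence $(e_d)_{d\in U}$ is weakly null in the reflexive space $X_T$. So it has a subsequence $(e_{d_r})$ equivalent to a normalized block sequence $(y_r)$ of $X_S$, and we may assume $\min\supp y_r\geq\gamma_r$. By Lemma \ref{in}, $\norm{\sum\mu_r\rho_ry_r}_S\geq1/8$ for every $\alpha$-pattern. By Lemma \ref{out}, $\norm{\sum\mu_r\rho_re_{d_r}}_T$ can be made arbitrarily small. This is a contradiction.
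\end{proof}

\begin{proof}[Proof of Theorem A]
Take $X_\xi=X_{T_\xi}$, with $T_\xi$ as in Theorem \ref{LR}. The family is Borel by Remark \ref{rem}(iv). Theorems \ref{minimal} and \ref{incomp} give the other assertions.
\end{proof}

\section{The uniformly convex variant}

Let $V_T$ be the Calder\'on product, with exponents $1/2$, of $[e_d:d\in U]\subset X_T$ and $\ell_2(U)$. That is, $V_T$ is the completion of $c_{00}(U)$ under the norm
\[
\norm{w}_{V_T}=\min\big\{\norm{x}_T^{1/2}\norm{z}_{\ell_2}^{1/2}:\ x,z\geq0,\ w^2=xz\big\}.
\]
Products are taken coordinatewise, and we take $x$ and $z$ with the same support as $w$. The Calder\'on product of a Banach lattice and $\ell_2$, with these exponents, is $4/3$-convex and $4$-concave with constants one. Hence $V_T$ is uniformly convex \cite[Theorem 1.f.1]{LT}. The minimum equals the infimum over $z$ with rational coordinates, so the family $(V_T)$ is Borel.

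We shall use the following observation repeatedly. Let $(w_r)$ be a block sequence and $(\sum a_rw_r)^2=xz$. Let $x_r,z_r$ be the restrictions of $x,z$ to $\supp w_r$. Then
\begin{equation}\label{fact}
a_r^2\norm{w_r}_{V_T}^2\leq\norm{x_r}_T\norm{z_r}_{\ell_2}.
\end{equation}

\begin{lemma}\label{Vsub}
Every subspace of $V_T$ contains a sequence equivalent to a subsequence of the basis of $V_T$.
\end{lemma}

\begin{proof}
Let $Y$ be a block subspace. By \eqref{fact}, \eqref{lower} and the Cauchy--Schwarz inequality, a sum $w$ of $N$ successive normalized vectors satisfies
\[
\norm{w}_{V_T}^2\geq(2m_j)^{-1}N^{3/2-1/q_j}\qquad\text{for every }j .
\]
The blocking argument of Lemma \ref{aver} now gives, for every $n$, vectors $u_1<\dots<u_n$ in the unit ball of $Y$ whose sum has norm at least $n^{3/4}/2$. Write $u_i^2=x_i'z_i'$ with $\norm{x_i'}_T\leq1$ and $\norm{z_i'}_{\ell_2}\leq1$. Put
\[
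w=n^{-3/4}\sum u_i,\qquad x=n^{-1}\sum x_i',\qquad z=n^{-1/2}\sum z_i' .
\]
Given $J$, Lemma \ref{aver} shows that for large $n$
\[
\norm{w}_{V_T}\geq\tfrac12,\qquad w^2=xz,\qquad\norm{x}_{T,J}\leq2,\qquad\norm{z}_{\ell_2}\leq1 .
\]

Choose such triples $(w_r,x^r,z^r)$ inductively, with successive ranges $B_r$ and with $J=J_r$. Let $d_r=\min B_r$. Proposition \ref{key} gives $\norm{\sum b_rx^r}_T\leq38\norm{\sum b_re_{d_r}}_T$. If $a_r^2=b_rc_r$ with $b_r,c_r\geq0$, then $(\sum a_rw_r)^2=(\sum b_rx^r)(\sum c_rz^r)$. Hence
\[
\Big\|\sum a_rw_r\Big\|_{V_T}\leq\sqrt{38}\,\Big\|\sum a_re_{d_r}\Big\|_{V_T}.
\]
Conversely, let $(\sum a_rw_r)^2=xz$ be any factorization. Lemma \ref{graft} gives $\norm{\sum\norm{x_r}_Te_{d_r}}_T\leq\norm{x}_T$. With \eqref{fact}, this yields $\norm{\sum a_re_{d_r}}_{V_T}\leq2\norm{\sum a_rw_r}_{V_T}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\beta$ witness $S\equiv T$, and let $D,D'\subset U$ be infinite. Choose $\beta$-separated intervals $B_r$ containing points $d_r\in D$ and $d_r'\in D'$. By Proposition \ref{key}, $(e_{d_r})$ in $X_S$ is equivalent to $(e_{d_r'})$ in $X_T$. The same then holds in $V_S$ and $V_T$. By Lemma \ref{Vsub}, every subspace of $V_S$ has a common subspace with every subspace of $V_T$. The case $S=T$ shows that $V_T$ is quasi-minimal.

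Now let $\alpha\in A(S)\setminus A(T)$, and suppose that $V_S$ and $V_T$ have a common subspace. Take $(\gamma_r)$ from Lemma \ref{in}. By Lemma \ref{Vsub} and reflexivity, some subsequence $(e_{d_r})$ of the basis of $V_T$ is equivalent to a normalized block sequence $(w_r)$ of $V_S$ with $\min\supp w_r\geq\gamma_r$. Given $K$, take the pattern of Lemma \ref{out} and put $a_r=\rho_r^{1/2}\mu_r^{3/4}$. The factorization $a_r^2=(\mu_r\rho_r)\mu_r^{1/2}$ shows that
\[
\Big\|\sum a_re_{d_r}\Big\|_{V_T}\leq2\cdot2^{-K/2}.
\]
On the other hand, let $(\sum a_rw_r)^2=xz$. By \eqref{fact}, Lemma \ref{in} and the Cauchy--Schwarz inequality,
\[
\frac12\leq\sum_{r\in G}\mu_r\leq\sum_{r\in G}\Big(\frac{\norm{x_r}_S}{\rho_r}\Big)^{1/2}\Big(\mu_r^{1/2}\norm{z_r}_{\ell_2}\Big)^{1/2}\leq2\norm{x}_S^{1/2}\norm{z}_{\ell_2}^{1/2}.
\]
So $\norm{\sum a_rw_r}_{V_S}\geq1/4$, a contradiction for large $K$. By Theorem \ref{LR}, the spaces $V_\xi=V_{T_\xi}$ are as required.
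\end{proof}

\begin{remark}
We do not know whether the spaces $V_T$ are minimal. Nor do our arguments decide whether having a common subspace remains complete analytic among hereditarily indecomposable spaces, or among the spaces of type (4) studied in \cite{AMP}. The rearrangement of trees in Proposition \ref{key} is not available for coded special functionals.
\end{remark}

\end{document}
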